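\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\id}{id}

\title{Rigidity of Circle Extensions of Weyl Chamber Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth $\Diff(S^1)$-valued cocycle over a genuinely higher-rank restriction of a Weyl chamber flow is smoothly cohomologous to a constant on a finite cover. No smallness or bunching is assumed. A nonlinear avalanche principle, combined with exponential mixing, confines all hyperbolicity in the fibers to invariant multisections. The theory of central extensions then applies to the complement of their basins.
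\end{abstract}

\maketitle

\section{Introduction}

This paper classifies the smooth circle extensions of higher-rank Weyl chamber flows. Earlier rigidity theorems for diffeomorphism-valued cocycles require the dynamics in the fibers to be weak in comparison with the hyperbolicity of the base. We show that for the circle no such hypothesis is needed.

Let $G$ be a simply connected semisimple Lie group whose simple factors all have real rank at least two. Let $\Gamma$ be an irreducible cocompact lattice, $X=G/\Gamma$, and $\mf h$ an $\R$-split Cartan subalgebra of the Lie algebra $\mf g$. A closed subgroup $A\subset\exp\mf h$ acts on $X$ by left translations. We assume that the action is {\it genuinely higher-rank}:

\begin{itemize}
\item[$(*)$] The projection of $\log A$ to each simple factor of $\mf g$ spans a subspace of dimension at least two.
\end{itemize}

This includes the partially hyperbolic Weyl chamber flow $A=\exp\mf h$ and the generic restrictions studied by Vinhage \cite{V}. A {\it circle extension} is a $C^\infty$ circle bundle $\pi:M\to X$ with a $C^\infty$ action of $A$ on $M$ such that $\pi(az)=a\pi(z)$. It pulls back to a circle extension over every finite cover $G/\Gamma'$.

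\begin{theorem}[The Main Theorem]\label{main}
Let $M$ be a circle extension of an action satisfying $(*)$. Then there are a finite index subgroup $\Gamma'\subset\Gamma$ and a smooth action $\theta:A\to\Diff^\infty(S^1)$ such that the pullback of $M$ to $G/\Gamma'$ is $C^\infty$ isomorphic, as a bundle with an $A$-action, to the product
\[ G/\Gamma'\times S^1,\qquad a(x,y)=(ax,\theta(a)y). \]
\end{theorem}

An extension on the trivial bundle is the same thing as a {\it cocycle}, that is, a map $\beta:A\times X\to\Diff^\infty(S^1)$ with $\beta(ab,x)=\beta(a,bx)\beta(b,x)$. In these terms the theorem reads as follows.

\begin{corollary}
For every $C^\infty$ cocycle $\beta:A\times X\to\Diff^\infty(S^1)$ there are $\Gamma'$ and $\theta$ as above, and a $C^\infty$ map $\Phi:G/\Gamma'\to\Diff^\infty(S^1)$, such that
\[ \beta(a,g\Gamma)=\Phi(ag\Gamma')\,\theta(a)\,\Phi(g\Gamma')^{-1}. \]
\end{corollary}

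Every action $\theta$ occurs. It may have fixed points which attract much faster than the base contracts, and infinitely many hyperbolic fixed points with unrelated exponents. The finite cover accounts for actions of finite quotients of $\Gamma$ on the circle. For a single hyperbolic flow nothing of this kind holds, since the return maps over finitely many periodic orbits can be chosen independently.

An action of $\Gamma$ on the circle induces a circle extension to which all of $G$ lifts. For such extensions the theorem is the finiteness of lattice actions on the circle, due to Ghys \cite{Gh} and Burger--Monod \cite{BM}, and for Kazhdan groups to Navas \cite{N1}. Theorem \ref{main} says that this rigidity persists when only the abelian group $A$ is assumed to lift. We construct a lift of $G$, and quote \cite{N1} in the last step.

The closest earlier results on cocycles are the following.
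\begin{enumerate}[(i)]
\item Katok and Spatzier \cite{KS1} proved rigidity of vector-valued cocycles over the standard Anosov actions.
\item Damjanovi\'c and Katok \cite{DK} introduced the periodic cycle functional for restrictions of Weyl chamber flows. Vinhage \cite{V} and Vinhage--Wang \cite{VW} developed it, by means of central extensions, into rigidity theorems for small cocycles with values in Lie groups.
\item Katok and Ni\c{t}ic\u{a} \cite{KN} treated diffeomorphism-valued cocycles close to the identity over Cartan actions on quotients of $SL(n,\R)$ and $SL(n,\mathbb C)$.
\item Over Anosov actions on infranilmanifolds, Katok, Ni\c{t}ic\u{a} and T\"or\"ok \cite{KNT} treated small cocycles, and Damjanovi\'c and Xu \cite{DX} treated bunched ones.
\end{enumerate}

In (ii)--(iv), smallness or bunching provides holonomies along the Lyapunov foliations, and the work lies in showing that cycles have trivial holonomy. For a general extension the usual limits defining these holonomies diverge. Our main task is to locate the hyperbolicity which makes them diverge.

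To do so we attach to a circle diffeomorphism numbers $\ell_k$ which behave like the logarithms of the norms of exterior powers of a matrix. They satisfy a version of the avalanche principle of Goldstein and Schlag \cite{GS}. We estimate them along an arbitrary orbit segment by perturbing the base point and making a detour in $A$ through a region where the perturbed orbit is typical. The detour is a nonlinear form of the higher-rank trick of \cite{KS1}, and is close in spirit to Schmidt's argument for shifts \cite{S}. It gives lower bounds. The matching upper bounds come from averaging along root subgroups, as in the work of Brown, Fisher and Hurtado \cite{BFH}, with the avalanche principle replacing the action of $G$ available there. The passage from uniform estimates to multisections is analogous to the criterion of Bochi and Gourmelon \cite{BG} for dominated splittings.

\subsection{Structure of the Paper}
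Section \ref{sec-lyap} fixes notation and states the results we quote. Section \ref{sec-sing} introduces the numbers $\ell_k$ and proves the avalanche principle. Section \ref{sec-unif} shows that their growth rates are independent of the base point. In Section \ref{sec-multi} we obtain the invariant multisections and linearize their basins. Section \ref{sec-hol} constructs actions of $G$ on the closures of the basins and on their complement, and Section \ref{sec-proof} shows that these form one smooth action. Section \ref{sec-rem} lists some cases that remain open.

\section{Lyapunov Exponents, Hyperplanes and Cycles}\label{sec-lyap}

Since $\log A$ is Zariski dense in its span, there are two elements of $A$ whose logarithms have independent projections to every simple factor. Passing to a double cover of $X$ if necessary, we orient the fibers of $M$. Squaring the two elements, we may assume that they preserve this orientation. They generate a group $A_0\cong\Z^2$ satisfying $(*)$, which we write additively. We identify the span of $\log A_0$ with $\R^2$, and write $[p]\in A_0$ for the integer part of $p\in\R^2$. All measures are probability measures, and {\it invariant} and {\it ergodic} refer to $A_0$ unless another group is named. Haar measure on $X$ is denoted by $m$.

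Let $\mf g=\bigoplus\mf g_\chi$ be the weight decomposition for $\R^2$. The nonzero weights lie on rays $\mc R_1,\dots,\mc R_{2\omega}$, numbered cyclically, with $\mc R_{i+\omega}=-\mc R_i$ and $\omega\ge2$. The weights on $\mc R_i$ define the {\it coarse Lyapunov subgroup} $U_i$. Their kernels are the {\it Lyapunov hyperplanes}, which divide $\R^2$ into {\it Weyl chambers}. For $t\neq0$ put
\[ U^\pm(t)=\exp\bigoplus_{\pm\chi(t)>0}\mf g_\chi. \]
Since $t$ has a nonzero component in every simple factor, $U^+(t)$ and $U^-(t)$ generate $G$. Whenever connected subgroups generate $G$, the elements near any given point can be written as words of a fixed shape in these subgroups, with letters depending smoothly on the element.

We quote three results. The second assertion of the first follows from mixing by the thickening argument of Margulis.

\begin{theorem}[\cite{KS1,KM}]\label{mixing}
There are $C,\eta>0$ such that for Lipschitz functions $f,\psi$ on $X$ and $n\in A_0$,
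\[ \Big|\int f(nx)\psi(x)\,dm-\int f\,dm\int\psi\,dm\Big|\le Ce^{-\eta|n|}\|f\|_{\rm Lip}\|\psi\|_{\rm Lip}. \]
For every $t\ne0$, the only $U^+(t)$-invariant measure on $X$ is $m$.
\end{theorem}

Let $\mc P$ be the free product of the $U_i$, topologized as a quotient of the disjoint union of their finite products. The group of {\it cycles} $\mc C$ is the kernel of $\mc P\to G$. A cycle is {\it stable} if its letters all lie in a single $U^-(t)$. Let $\mc S$ be the closure of the normal subgroup generated by the stable cycles. The next theorem is due to Vinhage for generic restrictions, and to Vinhage and Wang under $(*)$.

\begin{theorem}[\cite{V,VW}]\label{cycles}
\begin{enumerate}[(a)]
\item The group $\mc C/\mc S$ is central in $\mc P/\mc S$, and every continuous homomorphism from $\mc C/\mc S$ to $\R$ or $\R/\Z$ is trivial.
\item Every real-valued H\"older cocycle over an action satisfying $(*)$ is cohomologous to a constant by a continuous transfer function.
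\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{KS2}]\label{regularity}
Let $V_1,\dots,V_j$ be connected subgroups generating a connected Lie group. A continuous function on this group which has continuous derivatives of all orders along the cosets $V_ig$ is $C^\infty$.
\end{theorem}

This also holds for functions with values in a Banach space, since weakly smooth functions are smooth.

\subsection{Subadditive cocycles}
Let $A_0$ act on a compact metric space $Y$. Let $F:A_0\times Y\to\R$ be continuous, with $F(0,y)=0$ and $F(n+n',y)\le F(n,n'y)+F(n',y)$. For $p,q\in\R^2$ put
\[ F(p,q;y)=F([q]-[p],[p]y). \]
Moving $p$ or $q$ by a distance $\rho$ changes this by at most $C(\rho+1)$. For an invariant measure $\mu$, let $F^\mu(t)=\lim_T T^{-1}\int F(0,Tt;y)\,d\mu$. This limit commutes with ergodic decomposition. If $\mu$ is ergodic, Kingman's theorem in integer directions and the preceding bound give, for each $L$,
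\begin{equation}\label{kingman}
\sup_{|p|,|q|\le L}\big|T^{-1}F(Tp,Tq;y)-F^\mu(q-p)\big|\to0\quad\text{in }L^1(\mu).
\end{equation}
Cutting a segment into pieces of length $R\ge1$ and averaging over the position of the cuts gives
\begin{equation}\label{cut}
F(s_0t,s_1t;y)\le\frac1R\int_{s_0}^{s_1}\big(F(0,Rt;[st]y)+C\big)\,ds+CR.
\end{equation}

\begin{lemma}\label{limits}
Let $t,b\in\R^2$ be independent, and let $\mu_T$ be measures on $Y$, with $T\to\infty$. Suppose that the averages of $[st+rb]_*\mu_T$ over $(s,r)\in[0,T]\times[0,\sqrt T]$ converge to $\mu$. Then $\mu$ is invariant and
\[ F^\mu(t)\ge\limsup T^{-1}\int F(0,Tt;y)\,d\mu_T. \]
\end{lemma}

\begin{proof}
The parallelograms form a F\o lner family, so $\mu$ is invariant. Replacing $y$ by $[rb]y$ changes $F(0,Tt;y)$ by $O(\sqrt T)$. Apply \eqref{cut} at $[rb]y$ and integrate. Then let $T\to\infty$, and finally $R\to\infty$.
\end{proof}

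Give the fibers of $M$ a smooth metric of total length one, and let $\varphi(n,z)$ be the logarithm of the derivative of $n$ along the fiber at $z$. The {\it vertical exponent} of an ergodic measure $\mu$ on $M$ is the linear functional $\lambda_\mu=\varphi^\mu$. Applying Lemma \ref{limits} to $\pm\varphi$, we see that if $|\lambda_\mu(t)|\le\ve$ for all ergodic $\mu$ on a compact invariant set $K$, then
\begin{equation}\label{growth}
|\varphi([Tt],z)|\le(\ve+o(1))T\quad\text{uniformly on }K.
\end{equation}

\section{Singular Values of Circle Diffeomorphisms}\label{sec-sing}

Let $g$ be an orientation preserving $C^2$ diffeomorphism between circles of length one. Let $Y_k$ be the compact space of tuples $y_1\le\dots\le y_k\le y_{k+1}=y_1+1$, modulo integer translations, and put $I_i=[y_i,y_{i+1}]$. Define
\[ \Psi_k(g,y)=\sum_{i=1}^k\Big(\log g'(y_i)-\log\frac{|gI_i|}{|I_i|}\Big),\qquad \ell_k(g)=\max_{y\in Y_k}\Psi_k(g,y),\qquad \ell_0=0. \]
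If $I_i$ is a point, its summand is zero. Thus $\Psi_k$ is continuous, and it counts the derivative at a repeated point only once. It is additive under composition, so $\ell_k$ is subadditive. We have $\ell_1(g)=\max\log g'$. Repeating a point, and using the mean value theorem, gives
\begin{equation}\label{var}
0\le\ell_k(g)\le\ell_{k+1}(g)\le\Var(\log g').
\end{equation}
If the points $y_i$ are $\rho$-separated, and so are their images, then
\begin{equation}\label{sep}
\Big|\Psi_k(g,y)-\sum_i\log g'(y_i)\Big|\le k\log(1/\rho).
\end{equation}
If the $y_i$ are distinct and $y^{(i)}$ is obtained by deleting $y_i$, then
\begin{equation}\label{delete}
\Psi_k(g,y)-\Psi_{k-1}(g,y^{(i)})=\log g'(y_i)-\log\frac{D_i(gy)}{D_i(y)},\qquad D_i=\frac{|I_{i-1}||I_i|}{|I_{i-1}|+|I_i|}.
\end{equation}
For $k=1$ we put $\Psi_0=0$ and $D_1=1$. Otherwise $D_i$ lies between the length of the shorter interval adjacent to $y_i$ and half that length.

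Let $\ell_k(n,x)$ be the value of $\ell_k$ on the restriction of $n$ to the fiber over $x$. This is a subadditive cocycle on $X$. Since $|\ell_k(g)-\ell_k(\tilde g)|\le2k\sup|\log g'-\log\tilde g'|$, we have
\begin{equation}\label{lip}
\|\ell_k(n,\cdot)\|_{\rm Lip}\le C_ke^{C|n|}.
\end{equation}
For an invariant measure $\nu$ on $X$ we write $\Lambda_k^\nu(t)$ for $\ell_k^\nu(t)$.

\begin{lemma}\label{spectrum}
For every ergodic $\nu$ there is a finite or countable list of nonzero linear functionals $\lambda_i^\nu$, with $\sum|\lambda_i^\nu|<\infty$, such that
\[ \Lambda_k^\nu(t)=a_1^\nu(t)+\dots+a_k^\nu(t). \]
Here $a_1^\nu(t)\ge a_2^\nu(t)\ge\dots$ are the positive numbers among the $\lambda_i^\nu(t)$, completed by zeros if there are only finitely many.
\end{lemma}

\begin{proof}
For an ergodic $\mu$ on $M$ projecting to $\nu$, let $k_\mu\le\infty$ be the cardinality of the support of almost every conditional measure on a fiber. Our list consists of the nonzero $\lambda_\mu$, each repeated $k_\mu$ times.

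The function $\Psi_k$ is an additive cocycle on the bundle over $X$ with fiber $Y_k$. Lift $\nu$ to this bundle by choosing measurably a maximizer of $\Psi_k([Tt],\cdot)$ in each fiber. Lemma \ref{limits} then shows that $\Lambda_k^\nu(t)$ is the supremum of $\Psi_k^{\hat\mu}(t)$ over ergodic lifts $\hat\mu$ of $\nu$.

For such a lift, each $I_i$ is either almost surely a point or almost surely not. In the second case the logarithm of its expansion is a bounded measurable coboundary, and has mean zero. Hence $\Psi_k^{\hat\mu}=\sum\lambda_{\mu_i}$, where $\mu_i$ is the law of $y_i$ and the sum is over the nondegenerate intervals. Their left endpoints are distinct, so a given $\mu$ occurs at most $k_\mu$ times. This gives the upper bound for $\Lambda^\nu_k(t)$.

Conversely, take between one and $k$ entries of the list. In each fiber, sample the corresponding points independently from the conditional measures, conditioned on being distinct. Arrange them cyclically from a uniformly chosen first point, and repeat the last one to fill the tuple. This is an invariant lift of $\nu$, on which $\Psi_k$ has the sum of the chosen entries as its mean. Together with $\ell_k\ge0$, this gives the lower bound. Finally, \eqref{var} gives $\Lambda_k^\nu(t)\le C|t|$ with $C$ independent of $k$, so the list is summable.
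\end{proof}

We call $k\ge1$ a {\it gap of $\nu$ at $t$} if $a_k^\nu(t)>a_{k+1}^\nu(t)$. The same $k$ functionals are then the largest at all points near $t$, so $\Lambda_k^\nu$ is linear near $t$.

Now consider any sequence of composable diffeomorphisms $f_0,f_1,\dots$ of circles as above, with $|\log f_j'|\le C_0$ and $|(\log f_j')'|\le C_0$. Write $\ell_k(r,s)=\ell_k(f_{s-1}\cdots f_r)$, and use the same notation for $\Psi_k$ and for the logarithmic derivative $\varphi$ along an orbit. We use the usual distortion estimate: if the images of an interval at times $r,\dots,s-1$ have total length at most one, then $\varphi(r,s)$ varies by at most $C_0$ on it.

\begin{lemma}[Avalanche principle]\label{avalanche}
Fix $k\ge1$, $C_0$, and $0\le c_-<c_+$. There are $C_1,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$, $N\ge N_0(\delta)$ and any integer $L\ge2$. Let $\Lambda(r,s)$ be additive on subintervals of $[0,LN]$, and suppose that for $0\le s-r\le2N$,
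\begin{align*}
|\ell_k(r,s)-\Lambda(r,s)|&\le\delta N,\\
\ell_{k-1}(r,s)&\le\Lambda(r,s)-c_+(s-r)+\delta N,\\
\ell_{k+1}(r,s)&\le\Lambda(r,s)+c_-(s-r)+\delta N.
\end{align*}
Then there are $k$ orbits which are $e^{-C_1\delta N}$-separated at all times in $[0,LN]$, and whose logarithmic derivatives satisfy, for $0\le s-r\le N$,
\begin{equation}\label{expand}
\varphi_i(r,s)\ge c_+(s-r)-C_1\delta N,\qquad \sum_{i=1}^k\varphi_i(r,s)\ge\Lambda(r,s)-C_1\delta N.
\end{equation}
In particular, $\ell_k(0,LN)\ge\Lambda(0,LN)-(L+k)C_1\delta N$.
\end{lemma}

\begin{proof}
{\it One window.} On a window of length $2N$, choose a tuple of distinct points on which $\Psi_k$ is within $\delta N$ of its maximum. For a subwindow $[r,s]$, the upper bounds on the two complementary pieces give $\Psi_k(r,s)\ge\Lambda(r,s)-4\delta N$. By \eqref{delete} and the bound on $\ell_{k-1}$,
\begin{equation}\label{star}
\varphi_i(r,s)-\log D_i(s)+\log D_i(r)\ge c_+(s-r)-5\delta N.
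\end{equation}

We claim that $D_i\ge e^{-\kappa\delta N}$ throughout the window, where $\kappa=1+13C_0/c_+$. If this fails at some time, choose a subwindow $[r,s]$ of length $\lceil6\delta N/c_+\rceil$ containing that time. Let $J$ be the interval adjacent to $y_i$ which is shorter at time $s$. Lengths, and the numbers $D_i$, change by a factor of at most $e^{C_0}$ in each step. So for large $N$ the images of $J$ during $[r,s]$ have total length less than one. Then
\[ \log\frac{D_i(s)}{D_i(r)}\ge\log\frac{|J(s)|}{2|J(r)|}\ge\varphi_i(r,s)-C_0-\log2. \]
With \eqref{star} this bounds $\delta N$ by a constant, which is false for large $N$.

It follows from the claim, \eqref{star} and \eqref{sep} that, for a constant $C$, the $k$ orbits are $e^{-C\delta N}$-separated and satisfy \eqref{expand}, with $C$ in place of $C_1$, on every subwindow.

{\it Backward contraction.} Put $\rho=e^{-3C\delta N}$. Suppose that another orbit is within $2\rho$ of one of these $k$ orbits at time $s$. By induction, using \eqref{expand} and the distortion estimate, their distance at any earlier time $r$ in the window is
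\begin{equation}\label{back}
O\big(e^{-2C\delta N-c_+(s-r)}\big),
\end{equation}
and their logarithmic derivatives on subintervals of $[r,s]$ differ by $O(1)$.

{\it Matching the windows.} Let $y^j$ be the tuple chosen for $[jN,(j+2)N]$. Consider one orbit of $y^{j+1}$ during $[(j+1)N,(j+2)N]$. If it were at distance at least $\rho$ from all of $y^j$ at both ends, we could add it to $y^j$. By \eqref{sep} and \eqref{expand}, this would give $\ell_{k+1}\ge\Lambda+c_+N-O(\delta N)$ on that interval, which contradicts the hypothesis if $\delta$ is small. So the orbit is within $\rho$ of an orbit of $y^j$ at one of the two ends. By \eqref{back}, this holds at time $(j+1)N$ in either case. Separation shows that we obtain a bijection between the two tuples.

Now follow the orbits of the last tuple backward to time $0$. Suppose that they are within $\rho$ of $y^{j+1}$ at time $(j+1)N$. Then they are within $2\rho$ of $y^j$ at that time. By \eqref{back} they follow $y^j$ during $[jN,(j+1)N]$, with bounded distortion, and are within $\rho$ of $y^j$ at time $jN$. By induction they inherit separation and \eqref{expand} on every block, with a larger constant. The last assertion follows by summing and using \eqref{sep}.
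\end{proof}

\section{Uniformity of the Vertical Exponents}\label{sec-unif}

We omit the superscript when $\nu=m$, writing $\Lambda_k$, $a_k$ and $\lambda_i$. The parameter $T$ runs through the positive integers.

\subsection{Lower bounds}
Fix $t\ne0$ and $\delta>0$. For $v\in\mf g$ put
\[ \|v\|_T=\max_{0\le s\le T}|\Ad([st])v|,\qquad \Omega_T=\{v:\|v\|_T\le e^{-\delta T}\}. \]
A {\it random $\delta$-perturbation} of a point $x_T\in X$ is $y_T=gx_T$, where $g$ is distributed according to normalized Haar measure on $\exp\Omega_T$.

\begin{lemma}[Key Lemma]\label{detour}
Let $k$ be a gap of $m$ at $t$, and let $y_T$ be a random $\delta$-perturbation of an arbitrary point $x_T$. For every sufficiently large integer $L$, with probability tending to one,
\[ \ell_k(-LTt,LTt;y_T)\ge2LT\Lambda_k(t)-o(T). \]
\end{lemma}

\begin{proof}
Choose $t_\pm=t\pm t'$, with $t'$ small and independent of $t$, and choose $0\le c_-<c_+$, so that on the segment $[t_-,t_+]$ the function $\Lambda_k$ is linear, $a_k\ge c_+$ and $a_{k+1}\le c_-$. Let $\gamma:[0,2LT]\to\R^2$ be the path from $-LTt$ to $LTt$ with velocity $t_+$ on its first half and $t_-$ on its second half. It stays at distance at least $\kappa LT$ from the origin, where $\kappa>0$ is independent of $L$.

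The set $\Omega_T$ is convex and symmetric, and contains a ball of radius $e^{-CT}$. Using a tent function supported on $2\Omega_T$, we see that the law of $y_T$ is at most $C\psi_Tm$, where $\psi_T\ge0$ has integral one and Lipschitz norm at most $e^{C'T}$.

Let $j\in\{k-1,k,k+1\}$ and $r\le s\le r+2T$. Put $n=[\gamma(s)]-[\gamma(r)]$ and $f(x)=|\ell_j(n,x)-\Lambda_j(n)|$. Then $\int f\,dm=o(T)$ by \eqref{kingman}. Theorem \ref{mixing} and \eqref{lip} give
\[ \mathbb E\,f([\gamma(r)]y_T)\le o(T)+e^{(C''-\eta\kappa L)T}, \]
with $C''$ independent of $L$, $r$ and $s$. Fix $L$ so that the last term tends to zero.

Apply this estimate with $r/T$ and $s/T$ in a fine finite grid, and reach the other times by moving endpoints. For each $\delta'>0$, with probability tending to one, the fiber maps along $[\gamma(i)]y_T$ satisfy the hypotheses of Lemma \ref{avalanche}, with $N=T$, error $\delta'$, and $\Lambda(r,s)=\Lambda_k(\gamma(s)-\gamma(r))$. Their composition depends only on the endpoints of $\gamma$, because $A_0$ is abelian. Since $\delta'$ is arbitrary, the lemma follows.
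\end{proof}

\begin{lemma}\label{major}
For every ergodic $\nu$, we have $\Lambda_k^\nu(t)\ge\Lambda_k(t)$ for all $k$ and $t$.
\end{lemma}

\begin{proof}
The sequence $\Lambda_k^\nu(t)$ is concave and nondecreasing in $k$. The sequence $\Lambda_k(t)$ is affine between consecutive gaps, counting $0$ as the first, and is constant after the last gap if there is one. So we may assume that $k$ is a gap of $m$ at $t$.

Choose points $x_T$ along which the supremum in \eqref{kingman}, for $\ell_k$ and $\nu$, tends to zero. Let $y_T$ be a random $\delta$-perturbation of $x_T$, with $\delta$ small. The orbits of $x_T$ and $y_T$ are $O(e^{-\delta T})$-close along the segment $[0,Tt]$. Divide this segment into a fixed number of pieces, so short that \eqref{lip} makes the difference on each piece $o(1)$. Subadditivity gives
\begin{equation}\label{middle}
\ell_k(0,Tt;y_T)\le T\Lambda_k^\nu(t)+o(T).
\end{equation}

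Next we claim that, for a constant $\kappa$ depending only on $t$, the law of $[st]y_T$ tends to $m$ uniformly in $s\ge(1+\kappa\delta)T$. Let $w\in\log U^+(t)$. Translating $[st]y_T$ by $\exp w$ amounts to translating $y_T$ by $\exp w'$, where $w'=\Ad(-[st])w$. For suitable $\kappa$ we have $\|w'\|_T=O(e^{-2\delta T})$. Since $\|[v,v']\|_T\le C\|v\|_T\|v'\|_T$, the Baker--Campbell--Hausdorff formula gives
\[ \exp(w')\exp\Omega_T\subset\exp\big((1+o(1))\Omega_T\big). \]
So this translation changes the law by $o(1)$ in total variation. Every limit law is therefore $U^+(t)$-invariant, and equals $m$ by Theorem \ref{mixing}. The same argument, with $U^-(t)$, applies to $s\le-\kappa\delta T$.

By the claim and \eqref{cut}, the expected values of $\ell_k$ on the two segments $[-LTt,-\kappa\delta Tt]$ and $[(1+\kappa\delta)Tt,LTt]$ add up to at most $(2L-1)T\Lambda_k(t)+o(T)$. The two short segments joining these to $[0,Tt]$ contribute $O(\delta T)$. Comparing with Lemma \ref{detour} and using \eqref{middle}, we get
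\[ 2L\Lambda_k(t)\le(2L-1)\Lambda_k(t)+\Lambda_k^\nu(t)+C\delta, \]
where $C$ is independent of $L$ and $\delta$. Let $\delta\to0$.
\end{proof}

Say that an ergodic measure $\nu$ has {\it excess at $t$} if $\Lambda_k^\nu(t)>\Lambda_k(t)$ for some $k$.

\begin{corollary}\label{twodir}
If $\nu$ has excess at some point, and $t_1,t_2$ are independent, then $\nu$ has excess at one of $\pm t_1,\pm t_2$.
\end{corollary}

\begin{proof}
Summation by parts gives, at every $t$,
\[ \sum_k(a_k^\nu)^2-\sum_ka_k^2=\sum_k(a_k^\nu-a_k)^2+2\sum_k(a_k-a_{k+1})(\Lambda_k^\nu-\Lambda_k). \]
By Lemma \ref{major} the right side is nonnegative, and it vanishes exactly when there is no excess at $t$. The sum of the left sides at $t$ and $-t$ is the quadratic form $\sum_i\lambda_i^\nu(t)^2-\sum_i\lambda_i(t)^2$. A nonnegative quadratic form on $\R^2$ which vanishes at two independent vectors is zero.
\end{proof}

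\subsection{Upper bounds}

\begin{lemma}\label{average}
Let $U=\exp\mf u$ be a subgroup normalized by $A_0$. Let $v\in\mf g_\chi$, where $\chi\neq0$ and $[v,\mf u]\subset\mf u$, and suppose that some element of $A_0$ contracts $U'=\exp(\R v+\mf u)$. Let $t\in\ker\chi$. If some ergodic $U$-invariant measure has excess at $t$, then so does some ergodic $U'$-invariant measure.
\end{lemma}

\begin{proof}
Let $\nu$ be the given measure. At the first index $k$ with $\Lambda_k^\nu(t)>\Lambda_k(t)$ we have $a_k^\nu(t)>a_k(t)$. The excess therefore persists up to the next gap of $\nu$, and we may take $k$ to be that gap. Choose $b$ with $\chi(b)=-1$. Let $\nu_T$ be the average of $\exp(\xi v)_*\nu$ over $0\le\xi\le e^{T^{2/3}}$.

Fix $\kappa>0$, and let $y=\exp(\xi v)x$ with $\xi$ in this range. Along the segment $\gamma(s)=\kappa Tb+st$, $0\le s\le T$, the orbits of $x$ and $y$ are $e^{-\kappa T+o(T)}$-close. Take $N=\lfloor T/L\rfloor$, with $L$ fixed and large. By \eqref{lip}, the values of $\ell_{k-1},\ell_k,\ell_{k+1}$ for $x$ and for $y$ differ by $o(1)$ on windows of length at most $2N$. By \eqref{kingman}, for $x$ in a set of $\nu$-measure tending to one, Lemma \ref{avalanche} applies to $y$, with $\Lambda(r,s)=(s-r)\Lambda_k^\nu(t)$ and arbitrarily small error. Moving the endpoints of $\gamma$ to $0$ and $Tt$ gives
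\[ \ell_k(0,Tt;y)\ge T\Lambda_k^\nu(t)-C\kappa T-o(T). \]
As $\kappa$ is arbitrary, $\liminf T^{-1}\int\ell_k(0,Tt;y)\,d\nu_T\ge\Lambda_k^\nu(t)$.

Pass to a subsequence and apply Lemma \ref{limits}. We obtain an invariant measure $\nu'$ with $\Lambda_k^{\nu'}(t)>\Lambda_k(t)$. It is $U$-invariant, because $A_0$ and $\exp\R v$ normalize $U$. Each measure $[st+rb]_*\nu_T$ is an average along $\exp\R v$ over an interval of length at least $e^{T^{2/3}-\sqrt T-C}$. Hence $\nu'$ is $U'$-invariant. Since an element of $A_0$ contracts $U'$, the Mautner phenomenon shows that almost all ergodic components of $\nu'$ are $U'$-invariant. A set of components of positive measure has excess at $t$.
\end{proof}

\begin{proposition}\label{noexcess}
No ergodic measure on $X$ has excess at any point.
\end{proposition}

\begin{proof}
Let $S=\{i+1,\dots,j-1\}$ be a possibly empty set of at most $\omega-1$ consecutive indices, and let $U_S$ be generated by the $U_l$, $l\in S$. We prove the statement for $U_S$-invariant measures by downward induction on $|S|$. The case $S=\emptyset$ is the proposition.

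If $|S|=\omega-1$, then $U_S=U^+(t)$ for some $t$ annihilated by $\mc R_i$, and the measure is $m$.

If $|S|<\omega-1$, the rays $\mc R_i$ and $\mc R_j$ are not parallel. By Corollary \ref{twodir}, a measure with excess has excess at a vector $t$ annihilated by one of them, say $\mc R_i$. Order a basis of weight vectors of $\log U_i$ by decreasing length of the weight. Each vector normalizes the span of $\log U_S$ and the preceding vectors. Applying Lemma \ref{average} to them in turn, we obtain an ergodic $U_{S\cup\{i\}}$-invariant measure with excess at $t$. This contradicts the inductive hypothesis.
\end{proof}

\begin{proposition}\label{uniform}
For all $k$ and $t$, we have $\ell_k(0,Tt;x)\le T\Lambda_k(t)+o(T)$ uniformly in $x\in X$. If $k$ is a gap of $m$ at $t$, then $\ell_k(0,Tt;x)=T\Lambda_k(t)+o(T)$ uniformly in $x$.
\end{proposition}

\begin{proof}
If the upper bound failed, Lemma \ref{limits} applied to point masses would give an ergodic measure with excess.

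For the lower bound, let $x_T$ be arbitrary. By \eqref{lip}, if $\delta$ is large then every $\delta$-perturbation $y_T$ satisfies $\ell_k(0,Tt;y_T)=\ell_k(0,Tt;x_T)+o(1)$. Choose one which satisfies the conclusion of Lemma \ref{detour}. The upper bound on the two outer segments gives
\[ 2LT\Lambda_k(t)\le\ell_k(0,Tt;x_T)+(2L-1)T\Lambda_k(t)+o(T).\qedhere \]
\end{proof}

\section{Invariant Multisections and Their Basins}\label{sec-multi}

A {\it multisection} is a compact subset of $M$ on which $\pi$ is a finite covering of $X$.

\begin{proposition}\label{repeller}
Let $b\in A_0$ be nonzero, and let $c>0$ differ from all the $a_i(b)$. Then
\[ \Sigma(b,c)=\Big\{z\in M:\liminf_{j\to\infty}\varphi(jb,z)/j\ge c\Big\} \]
is either empty or a H\"older multisection invariant under $A$.
\end{proposition}

\begin{proof}
For $a\in A$, the difference $\varphi(n,az)-\varphi(n,z)$ is bounded in $n$ and $z$, so the set is $A$-invariant. Let $k$ be the number of $a_i(b)$ exceeding $c$. If $k=0$, the set is empty by the upper bound on $\ell_1$.

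Otherwise put $c_-=a_{k+1}(b)$ and $c_+=a_k(b)$. Choose $\delta$ small enough that $c_-+C_1\delta<c<c_+-C_1\delta$. By Proposition \ref{uniform}, Lemma \ref{avalanche} applies along every $b$-orbit with one large $N$. Letting $L\to\infty$, we find $k$ points in each fiber whose forward orbits are uniformly separated and satisfy
\begin{equation}\label{unifexp}
\varphi_i(r,s)\ge c(s-r)-C_2\quad(0\le r\le s),\qquad \sum_i\varphi_i(0,j)\ge(\Lambda_k(b)-C_1\delta)j-C_2.
\end{equation}
Here $C_2$ is independent of the fiber.

Let $z$ be any other point of the fiber. The $k$ orbits are uniformly repelling, so the orbit of $z$ is at a definite distance from all of them at infinitely many times $j$. If $z\in\Sigma(b,c)$, then \eqref{sep} gives
\[ \ell_{k+1}(jb,\pi z)\ge(\Lambda_k(b)-C_1\delta+c-o(1))j \]
at those times. This contradicts the upper bound $(\Lambda_k(b)+c_-+o(1))j$.

Thus $\Sigma(b,c)$ consists of exactly $k$ uniformly separated points in each fiber. It is also the set defined by the first condition in \eqref{unifexp}, which is closed. Hence it is a multisection.

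Finally, take two points on the same local sheet, over base points at a small distance $\rho$. Their $b$-orbits remain on a common local sheet for $j=\lfloor\kappa\log(1/\rho)\rfloor$ steps, if $\kappa>0$ is a small constant. Backward contraction then bounds their distance by $Ce^{-cj}+Ce^{Cj}\rho$. For small $\kappa$ this is a H\"older estimate.
\end{proof}

Let $\mc E$ be the set of nonzero vertical exponents of ergodic measures on $M$. Since $G$ is simply connected, its action on $X$ lifts uniquely to every multisection.

\begin{proposition}\label{sections}
For each $\lambda\in\mc E$ there is an $A$-invariant multisection $\Sigma_\lambda$ carrying all ergodic measures with exponent $\lambda$. The vertical tangent bundle along $\Sigma_\lambda$ has a continuous norm which every $n\in A_0$ multiplies by $e^{\lambda(n)}$. For each $\ve>0$, only finitely many $\lambda\in\mc E$ have $|\lambda|\ge\ve$.
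\end{proposition}

\begin{proof}
Choose $b$ and $c$ as above with $\lambda(b)>c$. By \eqref{kingman} and Birkhoff's theorem, $\Sigma=\Sigma(b,c)$ carries every ergodic measure with exponent $\lambda$. The action of $A_0$ on $\Sigma$ differs from the lifted translation action by a homomorphism to the finite group of deck transformations. Let $A_1$ be its kernel. Each component of $\Sigma$ is a quotient of $G$ by a finite index subgroup of $\Gamma$, on which $A_1$ acts by translations. By Theorem \ref{cycles}(b), the H\"older cocycle $\varphi$ is cohomologous on that component to a linear functional.

Let $\Sigma_\lambda$ be the union of the components where this functional is $\lambda$. It is $A$-invariant. The transfer functions give the required norm for $A_1$. Summing $e^{-\lambda(n)}\|Dn(\cdot)\|$ over representatives of $A_0/A_1$ gives one for $A_0$.

All $\lambda$ with $|\lambda|\ge\ve$ are obtained from four sets $\Sigma(b,c)$, in which $b$ is a generator of $A_0$ or its inverse. Each of these has finitely many components.
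\end{proof}

The sets $\Sigma_\lambda$ are pairwise disjoint. Choose $b\in A_0$ with $\lambda(b)<0$, and let $B_\lambda$ be the {\it basin} of $\Sigma_\lambda$, the set of points whose forward $b$-orbits converge to $\Sigma_\lambda$. It is open and $A$-invariant, and it meets each fiber in disjoint open arcs, one around each point of $\Sigma_\lambda$.

We use the standard nonstationary linearization \cite{KL}. If $z$ lies in the arc around $s\in\Sigma_\lambda$, measure the signed distance from $(jb)s$ to $(jb)z$ in the norm of Proposition \ref{sections}, and multiply it by $e^{-j\lambda(b)}$. By the distortion estimate, these numbers converge locally uniformly to a coordinate $y$. This identifies $B_\lambda$ homeomorphically with $\Sigma_\lambda\times\R$, and
\begin{equation}\label{linear}
n(s,y)=(ns,e^{\lambda(n)}y),\qquad n\in A_0.
\end{equation}
In particular $B_\lambda$ does not depend on $b$. Define an action of $G$ on $B_\lambda$ by
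\[ \sigma_\lambda(g)(s,y)=(gs,y). \]

\begin{lemma}\label{overlap}
If $B_{\lambda'}$ meets $\overline B_\lambda$, then $\lambda'$ is proportional to $\lambda$. If $t\in\ker\lambda$, then $\varphi([jt],z)=o(|j|)$ uniformly on $\overline B_\lambda$.
\end{lemma}

\begin{proof}
In the first case the two basins meet, since $B_{\lambda'}$ is open. If the exponents were independent, some $b\in A_0$ would make both negative. By \eqref{linear}, a common point would then converge to both $\Sigma_\lambda$ and $\Sigma_{\lambda'}$, which is impossible. By Proposition \ref{sections}, every ergodic measure on $\overline B_\lambda$ therefore has exponent proportional to $\lambda$. Apply \eqref{growth}.
\end{proof}

For $\ve>0$ put
\[ K_\ve=M\setminus\bigcup_{|\lambda|\ge\ve}B_\lambda. \]
This set is compact and $A$-invariant. All ergodic measures on it have $|\lambda_\mu|<\ve$, so \eqref{growth} applies to it in every direction.

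\section{Holonomies and the Group of Cycles}\label{sec-hol}

Fix a smooth connection on $M$ which preserves arc length in the fibers. For $v\in\mf g$, let $\tau_v$ be parallel transport along the paths $\exp(sv)x$, $0\le s\le1$. The next lemma is the usual construction of strong stable holonomies. We include it because we need it on compact sets which are not known to be manifolds.

\begin{lemma}\label{holonomy}
Let $t\ne0$ and $r\ge1$, and let $c>0$ satisfy $\chi(t)\le-c$ for all weights of $U^-(t)$. There is $\ve_0>0$ with the following property. Let $K\subset M$ be compact and invariant, with $|\varphi([jt],z)|\le C+\ve_0j$ for $z\in K$ and $j\ge0$.

Then for $z\in K$ and $u=\exp v\in U^-(t)$ there is a unique point $H_uz$ over $u\pi(z)$ such that
\begin{equation}\label{asym}
d([jt]z,[jt]H_uz)=O(e^{-cj/2})\qquad(j\to\infty).
\end{equation}
It is the limit of $[jt]^{-1}\tau_{v_j}[jt]z$, where $v_j=\Ad([jt])v$. The $r$-jets of these maps, in $v$ and the fiber variable, converge uniformly on compact subsets of $\log U^-(t)\times K$.
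\end{lemma}

\begin{proof}
Replacing $z$ by a fixed iterate, we may assume that $v$ is small. Put $z_j=[jt]z$. Use arc length $y$ from $z_j$ as a coordinate on its fiber, and transfer this coordinate to nearby fibers by $\tau_v$. The step from time $j$ to time $j+1$ is then given by maps $f_j(v,y)$ with uniformly bounded derivatives, and $f_j(0,0)=0$. Put
\[ F_j=f_{j-1}(0,\cdot)\cdots f_0(0,\cdot),\qquad Q_j(v,\cdot)=F_j^{-1}\,f_j(v_j,\cdot)^{-1}\,F_{j+1}. \]
The $j$th map in the statement is $Q_0Q_1\cdots Q_{j-1}$.

Let $\rho$ be small. On $|y|\le\rho e^{-2\ve_0j}$, the distortion estimate applies to all partial compositions in $F_j$. The chain rule then bounds the $C^{r+2}$ norms of $F_j$ and its inverse by $Ce^{C_r\ve_0j}$. Since $|v_j|\le Ce^{-cj}|v|$, on half of this interval we have
\[ \|Q_j-\id\|_{C^{r+1}}\le Ce^{-(c-C_r'\ve_0)j}, \]
where derivatives are taken in $v$ and $y$. The displacement itself satisfies this bound with an additional factor $|v|$.

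If $\ve_0$ and $v$ are small, the displacements caused by $Q_{j-1},\dots,Q_i$ keep the origin inside the interval on which $Q_{i-1}$ has been estimated. The $r$-jets of the compositions at $y=0$ therefore converge geometrically. At time $i$ the limit point has coordinate $\lim_jF_iQ_i\cdots Q_j(0)$, which gives \eqref{asym}.

Two points satisfying \eqref{asym} lie in one fiber. By the distortion estimate, their distance decays no faster than $e^{-\ve_0j}$, unless they coincide. This proves uniqueness.
\end{proof}

Thus $H_uz$ is continuous in $(u,z)$ and $C^r$ in $u$. On a closed arc contained in $K$, it is jointly $C^r$ in $u$ and the fiber variable, with positive derivative along the fiber. Uniqueness gives $aH_u=H_{aua^{-1}}a$ for every $a\in A$ preserving $K$. If the maps $H_u$ preserve $K$, it also gives $H_{uu'}=H_uH_{u'}$.

Let $x_0=e\Gamma$. We embed $M$ in a Euclidean space, so that maps into $M$ have $C^r$ norms.

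\begin{proposition}\label{basin}
The action $\sigma_\lambda$ extends to a continuous action on $\overline B_\lambda$, and:
\begin{enumerate}[(a)]
\item $\sigma_\lambda(u)=H_u$ for $0\neq t\in\ker\lambda$ and $u\in U^-(t)$;
\item $a\sigma_\lambda(g)=\sigma_\lambda(aga^{-1})a$ for $a\in A$;
\item each fiber of $\overline B_\lambda$ is a finite union of closed arcs, or the whole circle;
\item for every $r$, the restriction of $\sigma_\lambda(g)$ to the fiber over $x_0$ is a $C^\infty$ function of $g$ with values in the space of $C^r$ maps.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{overlap}, Lemma \ref{holonomy} applies to $\overline B_\lambda$ for $\pm t$ and every $r$. Let $z\in B_\lambda$ and $u\in U^-(t)$. Since $\lambda([jt])$ is bounded, \eqref{linear} shows that the points $[jt]z$ and $[jt]\sigma_\lambda(u)z$ remain in a compact subset of $B_\lambda$, and that their distance tends to zero. So $H_uz$ is asymptotic to $\sigma_\lambda(u)z$, and lies in the same fiber. It therefore belongs to $B_\lambda$, and by \eqref{linear} the two points are equal.

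The maps $H_u$ are continuous on $\overline B_\lambda$, and $U^\pm(t)$ generate $G$. Writing elements of $G$ as words gives the continuous extension, together with (a) and (b).

Suppose that $z_i\in B_\lambda$ tends to $z$. Choose $g_i\to e$ with $\pi(z_i)=g_i\pi(z)$. Then $\sigma_\lambda(g_i)^{-1}z_i$ lies in the fiber of $z$ and tends to $z$. So the fibers of $\overline B_\lambda$ are the closures of those of $B_\lambda$, which proves (c).

The function in (d) is continuous, again by writing $g$ as a word. Since $\sigma_\lambda(ug)=H_u\sigma_\lambda(g)$, it has continuous derivatives of all orders along the cosets of $U^\pm(t)$. Theorem \ref{regularity} shows that it is smooth.
\end{proof}

Choose one vector $t$ in each Weyl chamber. Every stable subgroup is contained in one of the corresponding groups $U^-(t)$. Given $r\ge2$, Lemma \ref{holonomy} applies to $K_\ve$ in all these directions as soon as $\ve$ is small.

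\begin{proposition}\label{neutral}
For small $\ve$ there is a continuous action of $G$ on $K_\ve$ in which each $u\in U_i$ acts by $H_u$. For every $\lambda\in\mc E$, it agrees with $\sigma_\lambda$ on $K_\ve\cap\overline B_\lambda$.
\end{proposition}

\begin{proof}
Write $K=K_\ve$, and let $u\in U^-(t)$ for one of the chosen vectors. By Proposition \ref{basin}(d), $\sigma_\lambda(g)$ moves points by $O(d(g,e))$. With (b), this shows that $\sigma_\lambda(u)z$ satisfies \eqref{asym} for every $z\in\overline B_\lambda$. Hence $H_u=\sigma_\lambda(u)$ on $K\cap\overline B_\lambda$. The same reasoning, applied to $H_u$ itself, shows that $H_u$ does not depend on the chamber used to define it.

The maps $H_u$ preserve $K$. Indeed, suppose that $z\in K$ and $H_uz\in B_\lambda$ with $|\lambda|\ge\ve$. Then $\sigma_\lambda(u)^{-1}H_uz$ lies in $B_\lambda$ and in the fiber of $z$, and it satisfies \eqref{asym} for the identity element. By uniqueness it equals $z$, contradicting $z\in K$.

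We obtain a continuous homomorphism from $\mc P$ to the homeomorphism group of $K$. It is trivial on stable cycles, since $H$ is a homomorphism on each $U^-(t)$. By Theorem \ref{cycles}(a), $\mc C$ acts on each fiber $K_x$ as an abelian group. This fiber is the whole circle or a finite union of closed arcs and points, and the action on each arc is $C^2$ and preserves orientation. We must show that this action is trivial.

If $K_x$ is the circle, the rotation number is a continuous homomorphism on $\mc C/\mc S$, and so it vanishes. The support of a $\mc C$-invariant measure then consists of fixed points. If $K_x$ is not the circle, the endpoints of its components lie in sets $\overline B_\lambda$, where $\mc P$ acts through $G$. So they are fixed.

In either case, a nontrivial action would have an arc with fixed endpoints and no common fixed point in its interior. By Kopell's lemma, an abelian group of $C^2$ diffeomorphisms of such an arc acts freely on the interior. By H\"older's theorem, it then has an injective translation number homomorphism to $\R$ (see \cite{N2} for both results). Translation numbers are continuous for uniform convergence, so this contradicts Theorem \ref{cycles}(a).

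The action therefore descends to $G$. It is continuous because elements of $G$ can be written locally as words depending smoothly on the element.
\end{proof}

\section{A Proof of Theorem \ref{main}}\label{sec-proof}

\begin{proposition}\label{lift}
There is a $C^\infty$ action $\sigma$ of $G$ on $M$, covering the action on $X$, such that $a\sigma(g)a^{-1}=\sigma(aga^{-1})$ for all $a\in A$ and $g\in G$.
\end{proposition}

\begin{proof}
{\it Gluing.} If $\lambda$ and $\lambda'$ are proportional, then $\sigma_\lambda$ and $\sigma_{\lambda'}$ agree on $\overline B_\lambda\cap\overline B_{\lambda'}$ by Proposition \ref{basin}(a). If they are independent, Lemma \ref{overlap} shows that this intersection meets no basin. It then lies in every $K_\ve$, and the actions agree on it by Proposition \ref{neutral}. The actions on different sets $K_\ve$ agree by the uniqueness in Lemma \ref{holonomy}.

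All these actions therefore combine to one action $\sigma$ on $M$. For each small $\ve$, the set $K_\ve$ and the sets $\overline B_\lambda$ with $|\lambda|\ge\ve$ form a finite closed cover of $M$, so $\sigma$ is continuous. The relation with $A$ holds on each of these pieces.

{\it Smoothness along the fibers.} Fix $r$, and take $\ve$ so small that Lemma \ref{holonomy} applies to $K_\ve$ with $r+1$ derivatives. Let $u\in U^-(t)$ for one of our chosen vectors $t$. The map $\sigma(u)$ is $C^r$ on each closed arc contained in a single piece. So it is $C^r$ along the fibers, except possibly at endpoints $z$ of components of the fibers of $K_\ve$.

On each side of such a point there is a closed arc contained in a single piece. Hence $\sigma(u)$ has one-sided $r$-jets $J^\pm(u,z)$. Put
\[ \Delta(u,z)=J^-(u,z)^{-1}J^+(u,z). \]
By Lemma \ref{holonomy} and Proposition \ref{basin}(d), we have $\Delta(u,z)=\id+O(d(u,e))$ for small $u$, uniformly in $z$. Let $n_j=[jt]$ and $u_j=n_jun_j^{-1}$. Equivariance gives
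\[ \Delta(u,z)=n_j^{-1}\,\Delta(u_j,n_jz)\,n_j, \]
where $n_j$ stands for its fiber jet at $z$. Since $z\in K_\ve$, this jet and its inverse have size $O(e^{C_r\ve j})$, while $d(u_j,e)=O(e^{-cj})$. If $\ve$ is small, letting $j\to\infty$ gives $\Delta(u,z)=\id$.

Thus $\sigma(u)$ is $C^r$ along every fiber, with bounds which are locally uniform in $u$. Writing $g$ as a word, we get the same conclusion for $\sigma(g)$. This holds for every $r$.

{\it Joint smoothness.} Identify the fiber over $x_0$ with $S^1$, and consider the continuous map
\[ h:G\times S^1\to M,\qquad h(g,y)=\sigma(g)y. \]
We have just shown that it has locally bounded derivatives of all orders in $y$. It also has locally bounded derivatives of every order $r$ along each $U_i$. This follows from Proposition \ref{basin}(d) on the closed basins with $|\lambda|\ge\ve$, and from Lemma \ref{holonomy} on $K_\ve$, where $\ve$ is chosen in terms of $r$. By interpolation, all these derivatives are continuous. Theorem \ref{regularity} shows that $h$ is $C^\infty$.

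The map $h$ covers $G\to X$ and is a diffeomorphism on each fiber, so it is a local diffeomorphism. Since $\sigma(g')h(g,y)=h(g'g,y)$, the action $\sigma$ is $C^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $a\in A$, the diffeomorphism $\hat\theta(a)=\sigma(a)^{-1}a$ preserves each fiber and commutes with $\sigma(G)$. It follows that $\hat\theta$ is a homomorphism. Let $\theta$ be its restriction to the fiber over $x_0$.

The group $\sigma(\Gamma)$ acts on the same fiber by orientation preserving $C^\infty$ diffeomorphisms. The group $G$ has property (T), and so does $\Gamma$. By Navas' theorem \cite{N1}, every such action of a discrete group with property (T) has finite image. Let $\Gamma'$ be the kernel. Then
\[ (g\Gamma',y)\longmapsto(g\Gamma',\sigma(g)y) \]
is a $C^\infty$ bundle isomorphism from $G/\Gamma'\times S^1$ to the pullback of $M$. It is equivariant, because
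\[ a\,\sigma(g)y=\sigma(a)\hat\theta(a)\sigma(g)y=\sigma(ag)\theta(a)y.\qedhere \]
\end{proof}

\section{Comments on the Remaining Cases}\label{sec-rem}

The proof uses the dimension of the fiber in an essential way. The functions $\ell_k$ rely on the cyclic order, and it is their summability which limits the number of strongly hyperbolic measures over a given base measure. For fibers of large dimension, actions of $\Gamma$ with infinite image provide further extensions, so the statement must also change. We do not know the answer in the following cases:

\begin{itemize}
\item Fibers of dimension at least two but below the bound in Zimmer's conjecture, where one may ask whether Theorem \ref{main} holds as stated.
\item Groups $G$ with rank one factors. Sections \ref{sec-sing} and \ref{sec-unif} use the higher-rank assumption only through Theorem \ref{mixing} and the existence of two independent weights, but the later sections use $(*)$ in full.
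\item Lattices which are not cocompact, where the averaging in Section \ref{sec-unif} could lose mass.
\end{itemize}

\end{document}
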